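\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\T}{\mathcal T}
\newcommand{\bdy}{\partial}
\newcommand{\td}{\widetilde}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\claim}[1]{\par\medskip\noindent{\it Claim. #1}\par\smallskip}

\begin{document}

\title[Product regions and Pachner moves]{Product regions and a polynomial bound on Pachner moves in hyperbolic $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed, orientable, hyperbolic $3$--manifold containing an embedded quasi-Fuchsian surface. It is shown that there is a polynomial $p_M$ such that any two triangulations of $M$, with $t_1$ and $t_2$ tetrahedra, are related by at most $p_M(t_1)+p_M(t_2)$ Pachner moves. The hypothesis holds whenever $b_1(M)\ge2$, and it holds in a finite cover of every closed hyperbolic $3$--manifold. The bounds previously published for such manifolds are towers of exponentials. The main tool is the product region of a normal surface, as used by Jaco and Rubinstein in crushing triangulations. If the deep product regions of a surface are trivial, then it cannot spiral for long, and polynomially many moves make it a subcomplex, although its weight may be exponential.
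\end{abstract}

\maketitle

\section{introduction}

Any two triangulations of a closed $3$--manifold are related by Pachner moves \cite{pac}. In this paper we ask whether, for a fixed manifold, polynomially many moves suffice. We show that they do for every closed, orientable, hyperbolic $3$--manifold containing an embedded quasi-Fuchsian surface; that is, a two-sided incompressible surface which does not split the manifold into $I$--bundles.

The problem is surveyed in \cite{lac-survey}. For a triangulation of $S^3$ with $t$ tetrahedra, Mijatovi\'c \cite{mij1} and King \cite{king} gave bounds of the form $2^{O(t^2)}$. For fibre-free Haken manifolds, Mijatovi\'c \cite{mij2} gave a tower of exponentials whose height grows with $t$. Our theorem covers all the closed hyperbolic manifolds in his class. Kalelkar and Phanse \cite{kp} treat geometric triangulations, with a bound that involves the lengths of the edges. Burton's experiments \cite{bur1} suggest that the true numbers are very small. For link diagrams, Lackenby \cite{lac-link} has recently used hierarchies to obtain a polynomial bound on Reidemeister moves for each link type. As in his theorem, and unlike in Mijatovi\'c's, our bound depends on the topological type.

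Following \cite{mij2}, we build a hierarchy into the given triangulation. The difficulty is that a normal surface may have exponential weight, so we cannot afford to subdivide along it. Our starting point is the idea behind crushing, due to Jaco and Rubinstein \cite{jr}. Nearly all the cells cut out by a normal surface are products. When these assemble into {\it trivial} product regions, each region can be treated as one cell, however large it is. We apply this at every depth, to the regions where $k$ consecutive sheets are parallel. If all sufficiently deep regions are trivial, an argument from plane topology shows that the surface has no long spirals. We can then merge the product cells by Pachner moves, one dyadic depth at a time. This is Section \ref{sect-product}.

In Section \ref{sect-crush} we combine this with crushing and $0$--efficiency to undo an arbitrary subdivision, which deals with the balls at the end of the hierarchy. In Section \ref{sect-least} we show that the deep product regions of a least weight quasiconvex surface are trivial. There remains the way in which each surface of the hierarchy is glued in. It could differ from the standard way by an exponentially large power of a Dehn twist. We rule this out in Section \ref{sect-mark}, by applying the bound on spirals to the surfaces of Kahn and Markovic in a finite cover. The main theorem is Theorem \ref{main}. The cases we do not settle are listed after it.

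Several ideas are borrowed. Working with the logarithm of the weight goes back to Agol, Hass and Thurston \cite{aht}, and the part played by spirals is familiar from curves on surfaces \cite{en}. Our count of bricks imitates the count of special factors in symbolic dynamics. Lemma \ref{sphere} is a variant of the description of vertex spheres by Jaco and Tollefson \cite{jt}. We describe crushing through dual spines, as in \cite{mat}; see also \cite{bur2}. The exchange arguments of Section \ref{sect-least} follow the pattern of \cite{jo}, and the bound on chains of annuli used there is well known; compare \cite{li}. Proposition \ref{marking} is in the spirit of the estimate of Lackenby and Purcell \cite{lp} for products, but is proved differently.

\section{cell-decompositions and Pachner moves}\label{sect-moves}

All $3$--manifolds are orientable. Triangulations are as in \cite{jr}, so tetrahedra need not be embedded. They are considered up to isomorphism. The Pachner moves are the $1$--$4$ and $2$--$3$ moves and their inverses. When we relate two simplicial triangulations, all intermediate triangulations will be simplicial. A triangulation with $t$ tetrahedra is carried to its barycentric subdivision by $O(t)$ moves \cite{mij1}.

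A {\it cell-decomposition} $K$ of a closed $3$--manifold is obtained from finitely many balls, each with its boundary divided into polygons, by pairing the polygons. Its {\it size} is the number of tetrahedra in its barycentric subdivision $K'$. It is {\it regular} if its closed cells are embedded. The second subdivision $K''$ is always simplicial. The decomposition $H(K)$ dual to $K'$ is regular, and $H(K)'=K''$. It has one $3$--cell for each cell of $K$, which we call the {\it handle} of that cell.

Each of our statements involves a size $n$, and {\it polynomial} means bounded by a polynomial in $n$. Two cell-decompositions are {\it close} if their second barycentric subdivisions are related by polynomially many Pachner moves. Thus $K$, $K'$ and $H(K)$ are close.

Suppose $v$ is a vertex of a simplicial triangulation and $U$ is a disk in its link. A {\it split} replaces the ball $v*U$ by the cone on its boundary from a new vertex. Shelling $U$ shows that this takes $|U|$ Pachner moves, which involve no tetrahedron outside $v*U$. Stellar subdivisions are splits.

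A {\it cut} of a cell-decomposition divides one cell in two. It divides an edge by a vertex, or a face by an arc between distinct corners, or a $3$--cell by a disk spanning a simple cycle in its boundary. Here corners and cycles are taken before identifications. If $L$ is any cellular subdivision of a polygon, then an ear decomposition shows that
\begin{equation}\label{ear}
L''\text{ is obtained from the polygon by }O(|L|)\text{ cuts.}
\end{equation}

\begin{lem}\label{cuts}
Cell-decompositions $K$ and $K_1$ of size at most $n$ are close in each of the following cases.
\begin{enumerate}
\item $K_1$ is obtained from $K$ by a cut.
\item $K_1$ is obtained from $K$ by subdividing edges and faces.
\item $K$ is regular, and $K_1$ is obtained by merging into one cell a sequence of $3$--cells, each meeting the union of its predecessors in a disk.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $c$ is cut by $w$ into $c_1$ and $c_2$. If $K$ is regular, split the barycenter of $c$ in $K'$ along the disk determined by $c_1\cap\bdy c$, and subdivide the new edge. The result is $K_1'$. In general, two disks divide the handle of $c$ into the handles of $c_1$, $w$ and $c_2$. So $H(K_1)$ comes from the regular decomposition $H(K)$ by $O(n)$ cuts. This proves (1).

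Part (2) follows from (1) and \eqref{ear}, applied to the faces of both decompositions. For (3), merge the cells one at a time. By (2) the common disk may be made a single face, and by (1) it may be erased.
\end{proof}

In particular, a regular decomposition of $S^3$ with two $3$--cells is close to the boundary $\bdy\Delta^4$ of the $4$--simplex.

Suppose a separating $2$--sphere $F$ is a subcomplex of $K$, and $X$ is one of its open sides. Let $K_X$ consist of the handles of the open cells in $X$, capped off with one $3$--cell. We write $\T_1\#\T_2$ for the result of removing a tetrahedron from each of two simplicial triangulations and identifying the boundaries.

\begin{lem}\label{sum}
If $X_1$ and $X_2$ are the sides of $F$, then $K$ is close to some $\T_1\#\T_2$, where $\T_i$ is close to $K_{X_i}$.
\end{lem}

\begin{proof}
The handles of the cells of $F$ form a product $F\times I$. Cut each of them along $F$. Let $\delta\subset F$ be the square lying in the handle of one edge. On each side of $F$, merge all the half-handles except the one over $\delta$, following a shelling of $F\setminus\delta$. Then make $F\setminus\delta$ a single face. Adding one diagonal to $\delta$ and the other to $F\setminus\delta$ turns $F$ into the boundary of a tetrahedron.

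Now cone all cells not in $F$, in order of increasing dimension. The result has the form $\T_1\#\T_2$, and ten stellar subdivisions turn it into the barycentric subdivision. If we cap off one side with a tetrahedron and merge this with its two neighbors, we obtain $K_{X_i}$. So Lemma \ref{cuts} gives both assertions.
\end{proof}

For a simplicial triangulation $\T$ of $S^3$, let $\gamma(\T)$ be the least number such that, whichever tetrahedron is marked, $\T$ can be carried to $\bdy\Delta^4$ by at most that many moves not involving the marked tetrahedron.

\begin{lem}\label{marked}
We have $\gamma(\T_1\#\T_2)\le\gamma(\T_1)+\gamma(\T_2)+1$. If $\T$ and $\T_1$ differ by one move, then $\gamma(\T)\le\gamma(\T_1)+O(|\T|)$.
\end{lem}

\begin{proof}
For the first statement, begin by simplifying the summand that does not contain the mark, keeping its gluing tetrahedron.

For the second, it suffices to transfer the mark from a tetrahedron $abcd$ to a neighbor $bcde$, up to isomorphism. Replace these two tetrahedra by the join of a path $a,w,y,e$ with the boundary of $bcd$, and mark $bcwy$. Contracting $aw$ and then $yd$ gives $\T$ with $abcd$ marked. Contracting $ye$ and then $wd$ gives $\T$ with $bcde$ marked. Each contraction is the inverse of a split. Complementary disks in a link give isomorphic splits, so each can be performed away from the mark.
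\end{proof}

\section{product regions}\label{sect-product}

\subsection{Sliding.}
Let $\T$ be a triangulation of a compact $3$--manifold $N$. Let $F$ be a properly embedded, two-sided surface meeting faces in arcs and tetrahedra in disks. We say $F$ is {\it admissible, of complexity $n$}, if
\begin{itemize}
\item $\T$ has at most $n$ tetrahedra;
\item the arcs and disks that miss $\bdy N$ are normal, except possibly for one octagon; and
\item the disks that meet $\bdy N$ have at most $n$ sides in all.
\end{itemize}
We write $W$ for the total number of disks.

The cells of $F$ are its points on edges, its arcs and its disks. Two of them are {\it neighbors} if they miss $\bdy N$, are normally parallel, and have no cell between them. The region between neighbors is a {\it product cell}, of dimension one, two or three. A {\it stack} is a maximal sequence of successive neighbors. There are polynomially many stacks.

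Let $\td F$ consist of two copies of $F$, one for each transverse direction. We orient it by that direction. If a cell of $\td F$ has a neighbor in its direction, let $\sigma$ carry it to that neighbor, keeping the direction. The cells on which $\sigma^k$ is defined form a subcomplex $P_k$ of $\td F$. We say that they {\it slide} $k$ steps.

Neighbors have the same incidences with the simplices of $\T$. So $\sigma$ extends over the two-dimensional handles of the cells of $P_1$, and is simplicial on the second barycentric subdivision of $\td F$. The domain $E_k$ of the extended map $\sigma^k$ is a regular neighborhood of $P_k$. The map $\sigma$ is injective, preserves orientation and has no periodic points. Only the last cell of a stack fails to slide, so $\bdy E_1$ has polynomially many edges.

We say $F$ is {\it $m$--trivial} if every component of $P_k$ is contractible, for all $k\ge m$. The components of $E_k$ are then disks. In this section $m\ge1$ is a constant, on which the polynomials may depend.

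\begin{lem}\label{weight}
If $F$ is $m$--trivial, then $\log W$ is polynomial.
\end{lem}

\begin{proof}
With real coefficients, $1-\sigma\colon C_*(P_{m+1})\to C_*(P_m)$ is an injective chain map. Its cokernel has a generator for each directed stack with more than $m$ cells. Since $H_2(P_m)=H_1(P_{m+1})=0$, the cokernel has no nonzero $2$--cycle.

A real solution of the homogeneous matching equations, supported on the disk types of these large stacks, gives such a cycle. Hence the coordinates of $F$ at the large stacks are determined by the remaining disks, of which there are $O(n)$. The equations have bounded coefficients, and Cramer's rule gives the result.
\end{proof}

\subsection{Spirals.}
A {\it Brouwer homeomorphism} is an orientation-preserving homeomorphism $g$ of the plane without fixed points. We use two classical facts about it \cite{gui}.
\begin{itemize}
\item[(B1)] If a disk $R$ misses $gR$, then it misses $g^jR$ for all $j\ne0$. In particular, $g$ has no periodic points.
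\item[(B2)] If $\alpha$ is an arc from $v$ to $gv$ and $\alpha\cap g\alpha=\{gv\}$, then the arcs $g^j\alpha$, $j\in\mathbb Z$, form an injective line.
\end{itemize}

\begin{lem}\label{strip}
Suppose $g$ is a Brouwer homeomorphism, $E$ is a disk, and $E\cup gE$ is triangulated so that $g\colon E\to gE$ is simplicial. Suppose $\ell=(v_0,\dots,v_L)$ is a simple edge path in $E$, and $gv_i=v_{i+s}$ for $0\le i\le L-s$, where $s\ge1$. Then $\lfloor L/s\rfloor<2|\bdy E|$, where $|\cdot|$ counts edges.
\end{lem}

\begin{proof}
Call such a path {\it periodic}, with $\lfloor L/s\rfloor$ periods. If it has at least two periods, then by (B2) it lies in an injective line $(v_i)_{i\in\mathbb Z}$. Let $e_i$ be the arc of this line from $v_i$ to $v_{i+1}$.

Suppose $\ell$ lies in a subdisk $\Omega$ of $E$ which is a subcomplex. The map $g$ carries the star of an interior vertex of $\Omega$ onto a neighborhood of the image vertex. So if an end of $\ell$ is interior to $\Omega$, the next arc of the line at that end is an edge of $\Omega$. Thus $\ell$ extends at either end until it reaches $\bdy\Omega$. It therefore suffices to prove the following.

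\claim{If the ends of a periodic path $\ell$ are joined by an arc $\beta\subset\bdy E$, then $\ell$ has at most $2|\beta|-1$ periods.}

Take a counterexample with $|\beta|$ least. It has at least two periods. It misses the interior vertices of $\beta$, since dividing $\ell$ and $\beta$ at such a vertex loses at most one period. So $\ell\cup\beta$ bounds a disk $\Omega\subset E$. Subject to the choice of $|\beta|$, let $\Omega$ have as few triangles as possible.

Neither $e_{-1}$ nor $e_L$ lies in $\Omega$. Otherwise we could extend $\ell$ until it reached $\bdy\Omega$ again, necessarily at an interior vertex of $\beta$, and so shorten $\beta$.

Let $\Phi_i$ be the fan of triangles of $\Omega$ at $v_i$. Since $g$ preserves orientation, it carries the triangle on $e_i$ to the triangle on $e_{i+s}$ when both edges are in $\ell$. Comparing fans one triangle at a time, and using the last paragraph at the two ends, we find
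\begin{equation}\label{fans}
g\Phi_i=\Phi_{i+s}\quad(0<i<L-s),\qquad g\Phi_0\subsetneq\Phi_s,\qquad \Phi_L\subsetneq g\Phi_{L-s}.
\end{equation}

Suppose $\Phi_i$ is a single triangle for some $0<i<L$. By \eqref{fans}, $i$ is congruent to neither $0$ nor $L$ modulo $s$, and all the fans with index congruent to $i$ are single triangles. Push $\ell$ across them. The new path is periodic and still contains $v_0,v_s,v_{2s},\dots$. It is a counterexample with a smaller disk. So there is no such $i$.

Next we find an edge $e_p$ of $\ell$ such that no triangle on an edge $e_{p+js}$ of $\ell$ has its third vertex on $\ell$. A {\it chord} is an edge of $\Omega$, not in $\ell$, with both ends on $\ell$. If there is no chord, any $p$ will do. Otherwise let $\kappa=[v_p,v_q]$ be a chord with $q-p>0$ least, and let $\Omega_0$ be the disk it cuts off along $\ell$. Let $z$ be the third vertex of the triangle on $e_p$. Then $z$ is interior to $\Omega_0$, for otherwise the choice of $\kappa$ would make $\Phi_{p+1}$ a single triangle.

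Suppose $0\le p+js<L$ and $g^jz=v_r\in\ell$. By \eqref{fans}, $g^j\kappa$ is an edge of $\Omega$; use the fan at $v_p$ if $j\ge0$, and that at $v_q$ if $j<0$. The disk $g^j\Omega_0$ is bounded by this edge and part of the line, and $v_r$ is in its interior.

If $r>q+js$, the part of $\ell$ from $v_{q+js}$ to $v_r$ meets the boundary of this disk only at its first vertex. So $e_{q+js}$ enters the interior of $g^j\Omega_0$, and $e_q$ lies in $\Omega_0$ and enters its interior. But $e_q$ either lies in $\bdy\Omega$ or is $e_L$, a contradiction. If $r<p+js$, the same argument applies to $e_{p-1}$.

So $e_p$ is as required. Push $\ell$ across the triangles on all the edges $e_{p+js}$. Their third vertices are distinct, by (B1). Again we obtain a periodic path with no fewer periods. It either meets the interior of $\beta$ or bounds a smaller disk with $\beta$, and both are impossible.
\end{proof}

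To apply this to $\sigma$, we use a device of Brown \cite{bro}. Suppose $E'\subset E$ are disks which are subcomplexes of the subdivided surface $\td F$. Suppose $g=\sigma^d$ is defined on $E$, and $gE'\subset E$. Cap off the boundary of the component containing $E$, and extend $g$ to an orientation-preserving homeomorphism of this closed surface. The component of the complement of the fixed set that contains $E$ is invariant. It is not a sphere, so its universal cover is a plane. Lift $E$, and lift the homeomorphism so that it carries the lift of $E'$ into the lift of $E$. We have now placed $E$ in the plane, with a Brouwer homeomorphism that agrees with $g$ on $E'$ and satisfies the hypothesis of Lemma \ref{strip}.

\begin{prop}\label{spiral}
Suppose $F$ is $m$--trivial. There is a polynomial $\nu=\nu(n)$ such that, if $x$ and $\sigma^dx$ lie in the same component of $E_k$ and $d\ge1$, then $k\le\nu d$.
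\end{prop}

\begin{proof}
Let $R$ be the component. We may take $d$ least with $R\cap\sigma^dR\ne\emptyset$. Put $u=d+m$, and assume $k\ge10u$, since otherwise we are done. For $h+i\le k$, let $L_h(i)$ be the component of $E_h$ containing $\sigma^iR$. It is a disk if $h\ge m$, and it has period $d$ as a function of $i$. Let $E=L_{4u}(0)$.

\claim{$E$ misses $\sigma^eE$ for $0<e<d$.}

Otherwise $L_{3u}(0)=L_{3u}(e)$, and so $L_{2u}(i)=L_{2u}(i+e)$ for $0\le i\le u$. Hence $L_{2u}(i)$ has period $f=\gcd(d,e)<d$. Then $g=\sigma^f$ carries $L_{2u}(0)$ into $L_u(0)$, and $g^jR\subset L_{2u}(0)$ for $0\le j\le d/f$. Place this pair of disks in the plane. Since $R$ meets $g^{d/f}R$, it meets $gR$ by (B1). This contradicts the choice of $d$ and proves the Claim.

\smallskip
Each edge of $\bdy E$ is carried to an edge of $\bdy E_1$ by some $\sigma^i$ with $0\le i<4u$. By the Claim, the values of $i$ which occur for one edge of $\bdy E_1$ differ by at least $d$. So $|\bdy E|\le(4u/d+1)|\bdy E_1|$, which is polynomial.

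Now $g=\sigma^d$ carries $L_{5u}(0)$ into $E$, and $g^jR\subset L_{5u}(0)$ for $0\le jd\le k-5u$. Place this pair of disks in the plane. Let $\alpha$ be a shortest edge path in $R$ joining some vertex $v$ to $gv$. Then $\alpha\cap g\alpha=\{gv\}$, since any other common vertex would give a shorter such path. By (B2), the iterates of $\alpha$ form a periodic path in $E$ with at least $(k-5u)/d$ periods. Lemma \ref{strip} gives $k\le5u+2d|\bdy E|$.
\end{proof}

\subsection{Making a surface a subcomplex.}

\begin{thm}\label{insert}
Suppose $\T$ is a triangulation of a closed $3$--manifold, and $N$ is obtained by splitting along a subcomplex $G$, possibly empty. Suppose $F\subset N$ is admissible and $m$--trivial. If $F$ has a sphere component, suppose that no component of $P_1$ contains half of the disks of that sphere. Then $\T$ is close to a cell-decomposition, of polynomial size, in which $F$ and the simplices of $G$ are subcomplexes. Its $3$--cells are those cut out of $\T$ by $F$, except that product cells are merged into regions of the form $\text{disk}\times I$.
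\end{thm}

\begin{proof}
Here ``product cell'' means one of dimension three. Its {\it depth} is the number of product cells between it and the nearer end of its stack.

Let $k\ge m$. A {\it $k$--plate} is either a single product cell of depth less than $k$, or a maximal union of cells of depth at least $k$ that is connected through vertical faces. A plate of the second kind corresponds to the closure of a component of the interior of $P_{2k+1}$. This closure is a disk, because the components of $P_{2k+1}$ are contractible. So every plate has the form $D\times I$. Its {\it perimeter} is the number of arcs of $F$ in $\bdy D$.

A {\it brick} is a pile of plates, the top of each being exactly the bottom of the next. A partition of the product cells into bricks determines a cell-decomposition. Its $3$--cells are the bricks and the non-product cells. Its $1$--skeleton consists of the edges of the non-product cells, the boundaries of the tops and bottoms of the bricks, and the parts of the edges of $\T$ in the sides of the bricks.

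The vertical faces of this decomposition are rectangles. A horizontal face is a component of the intersection of two open disks in $F$. By hypothesis these disks do not cover a sphere, so the face is a disk. The size of the decomposition is polynomial in $n$ and the total perimeter of the bricks.

\claim{The $k$--plates can be grouped into polynomially many bricks.}

The cells of depth less than $k$ form at most two bricks in each stack. Consider any other plate, with a transverse direction. Its translate by one step is again a plate, unless it contains a cell of depth exactly $k$ or adjoins a cell of depth exactly $k-1$. There are polynomially many such cells. So there are polynomially many maximal piles. Call the resulting partition $\mathcal B_k$.

\claim{For $k=2^jm\le2W+m$, every $k$--plate has polynomial perimeter. It is divided into $2k$--plates by polynomially many vertical faces of product cells.}

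Give a $k$--plate a transverse direction. If two of its cells lie in one stack and are directed alike, then they are at least $k/\nu$ apart, by Proposition \ref{spiral}. So the plate contains at most $4(\nu+1)$ cells of each stack with depth in $[k,2k)$. Every dividing face adjoins such a cell, which proves the second statement.

Each side of an $m$--plate adjoins a non-product cell or a cell of depth less than $m$. So the total perimeter of all the $m$--plates is polynomial. Each doubling of $k$ adds only a polynomial to the bound on the perimeter, and by Lemma \ref{weight} there are polynomially many doublings. This proves the Claim.

\smallskip
We pass from $\mathcal B_k$ to $\mathcal B_{2k}$ in three steps. First cut the bricks of $\mathcal B_k$ horizontally, at each level containing the top or bottom of a brick of $\mathcal B_{2k}$. Next cut each resulting brick $D\times I$ vertically, along the division of $D$ into $2k$--plates. Finally, rejoin the pieces of each brick of $\mathcal B_{2k}$.

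The first and last steps take polynomially many cuts or inverse cuts. For the second, let $L$ be the overlay of the division of $D$ with the edges in the top and bottom of the brick. It has polynomial size, as all its edges are arcs of $F$. Subdivide the top and bottom by $L''$. By \eqref{ear}, both $D$ and its division can be cut to $L''$, and the product of each of these cuts with $I$ is a cut.

For $k>W$, the bricks may be taken to be the stacks. That decomposition is obtained from $\T$ by cutting along the end disks of the stacks and the disks meeting $\bdy N$. The arcs of $\bdy F$ on the two sides of $G$ may cross, but this adds only polynomially many vertices, away from the bricks. At the other extreme, cut $\mathcal B_m$ into its polynomially many plates. Then $F$ is a subcomplex, and Lemma \ref{cuts} finishes the proof.
\end{proof}

\section{crushing and subdivisions}\label{sect-crush}

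We shall need to simplify the interior of a subdivided ball. For this we crush along spheres with trivial product regions.

Recall that a triangulation is {\it $0$--efficient} if all its normal spheres are vertex-linking. By \cite[Section 5]{jr}, a $0$--efficient triangulation of $S^3$ has one or two vertices. If it has one, then it contains an {\it octagonal} sphere, that is, a sphere which is normal except for one octagon. This last fact rests on the theorem of Rubinstein and Thompson \cite{rub,tho}.

For a closed normal or octagonal surface $\Sigma$, let $P(\Sigma)$ be the $2$--complex obtained from the product cells of all dimensions by collapsing their $I$--fibers.

\begin{lem}\label{sphere}
Suppose $\T$ is a triangulation of $S^3$ that is either not $0$--efficient, or is $0$--efficient with one vertex. Let $V$ be the union of the vertex links. There is a $2$--sphere $F$, normal and not vertex-linking in the first case and octagonal in the second, such that $H_1(P(F\cup V);\mathbb R)=0$. Moreover, $F$ satisfies the hypotheses of Theorem \ref{insert} with $m=1$.
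\end{lem}

\begin{proof}
Start with any sphere $F_0$ of the required kind. Consider the nonnegative solutions of the matching equations that use only triangles and the disk types of $F_0$. Project this cone to the quadrilateral and octagon coordinates. The kernel of the projection is spanned by the vertex links.

Each extreme ray of the image is represented by a surface with no vertex-linking component. Some positive combination of these surfaces equals $F_0$ plus a nonnegative combination of vertex links. Following Casson (see \cite{jr}), consider the Euler characteristic minus the number of octagons. This linear function is positive on some component $F$ of one of the surfaces. Then $F$ is a sphere of the required kind. By extremality, every real solution supported on the disk types of $\Sigma=F\cup V$ is a combination of the components of $\Sigma$.

Color the components of $S^3\setminus\Sigma$ alternately, and orient $\Sigma$ as the boundary of one color. Neighboring disks then have opposite orientations. Sending a cell of $P(\Sigma)$ to the sum of its two ends, oriented in parallel, gives an injective chain map $C_*(P(\Sigma))\to C_*(\Sigma)$. The cokernel $C$ has a generator for each stack, and its $2$--cycles are the real solutions just considered. So the first map in the exact sequence
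\[
H_2(\Sigma)\to H_2(C)\to H_1(P(\Sigma))\to H_1(\Sigma)=0
\]
is onto, and $H_1(P(\Sigma))=0$.

Each component of $P(\Sigma)$ is a spine of a surface in $S^3$. This surface is not a sphere, as no two components of $\Sigma$ are parallel. So it is a disk. Now $P(F)$ is a union of components of $P(\Sigma)$. Hence the components of $P_1$ are contractible, and they come in disjoint isomorphic pairs on the same side of $F$. Each therefore has fewer than half of the disks of $F$.

Finally, let $c$ be a simple edge cycle in $P_k$. The smaller disk bounded by $c$ lies in $P_1$, and $\sigma$ carries it to the smaller disk bounded by $\sigma c$. By induction it lies in $P_k$. So $F$ is $1$--trivial.
\end{proof}

\begin{prop}\label{gamma}
If $\T$ is a triangulation of $S^3$ with $t$ tetrahedra, then $\gamma(\T'')$ is polynomial in $t$.
\end{prop}

\begin{proof}
By Lemma \ref{marked}, passing to a close decomposition changes $\gamma$ by at most a polynomial.

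Suppose first that Lemma \ref{sphere} applies, and let $K$ be the decomposition that Theorem \ref{insert} gives for $F$. By Lemma \ref{sum}, it is enough to consider $K_X$ for each side $X$ of $F$. Let $Q$ be the $2$--complex dual to the open cells of positive dimension in $X$. It is a spine of $X$ with the vertices removed. Merging product cells into plates does not change its underlying polyhedron.

\claim{If $F$ is normal, then $K_X$ is close to a decomposition of bounded size, or to a triangulation with one tetrahedron for each truncated tetrahedron in $X$.}

This is crushing along $F$. The polyhedron $Q$ is simple. Its true vertices come from the tetrahedra without quadrilaterals whose centers lie in $X$. Its $2$--dimensional strata retract to components of $P(F\cup V)$, and so they are disks. Therefore its singular graph is connected.

Fill in the complementary balls of $Q$. Up to subdivision of faces, $K_X$ is the handle decomposition of the resulting cell-decomposition of $S^3$. By Lemma \ref{cuts} we may make each stratum a single face. If there is no true vertex, what remains is a circle with at most three disks attached. Otherwise it is a special spine, and it has the same handle decomposition as its dual triangulation. This proves the Claim.

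\claim{If $\T$ is $0$--efficient, then $K_X$ is close to $\bdy\Delta^4$.}

The octagon has a compressing half-disk on the side $X$, running along an edge of $\T$. Add it to $K$ as a face. The dual edge of $Q$ is free. If the vertex of $\T$ lies in $X$, also remove from $Q$ the $2$--cell dual to a segment joining that vertex to $F$. We now have a spine of a ball. Collapse it as far as possible, beginning with the free edge. Let $Q_0$ be the union of the remaining closed $2$--cells.

Suppose $Q_0\ne\emptyset$. It has no free edges. In each cell cut out by $F$, its link is therefore a subgraph of the $1$--skeleton of a tetrahedron with no vertex of valence one. The complementary regions of such a graph have three or four sides, so the boundary of a regular neighborhood $N(Q_0)$ is normal.

Adding $0$--handles and $1$--handles to $N(Q_0)$ gives a ball, so its components are balls. Each is bounded by a vertex link and does not contain the vertex. It is therefore the complement of a neighborhood of the vertex. But then it meets $F$, a contradiction.

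So the spine collapses to a point. List the $3$--cells of $K_X$ as follows: the cap; the handles of the segment and the vertex, if these were used; and the other handles in the order of the collapse. Each cell but the last meets the union of its predecessors in a disk. Lemma \ref{cuts} proves the Claim.

\smallskip
If $\T$ is $0$--efficient with two vertices, remove from its dual spine the $2$--cell dual to an edge joining them. The same argument shows that $\T$ is close to $\bdy\Delta^4$. This time a component of $N(Q_0)$ would contain the other vertex.

Thus, at polynomial cost, we either finish or pass to at most two triangulations of $S^3$ with fewer than $t$ tetrahedra between them. By Lemma \ref{marked} the costs add, and there are at most $t$ such steps in all.
\end{proof}

\begin{thm}\label{subdivide}
Suppose $K_0$ is a cell-decomposition of a closed $3$--manifold, and $K$ is a subdivision of $K_0$ of size $n$. Then $K$ and $K_0$ are close.
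\end{thm}

\begin{proof}
Let $B$ be an open $3$--cell of $K_0$. The handles of the cells of $K$ in $B$ form an embedded ball in $H(K)$. Let $X$ be its complement. By Lemma \ref{sum} and Proposition \ref{gamma}, $H(K)$ is close to $H(K)_X$. The same is true if the ball is first made a single $3$--cell. So $K$ is close to the decomposition in which $B$ has been restored, which is no larger. Do this for each $B$, and then apply Lemma \ref{cuts}(2).
\end{proof}

\section{least weight surfaces}\label{sect-least}

From now on $M$ is a closed hyperbolic $3$--manifold. In this section we fix a compact, connected, irreducible, $\pi_1$--injective submanifold $N$, possibly $M$ itself. We also fix a properly embedded, two-sided, incompressible surface $F_0\subset N$, without sphere components. We assume that the fundamental group of each component of $F_0$ is quasiconvex in $\pi_1(M)$. Constants and polynomials may now depend on such fixed data, but not on the triangulation.

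\begin{thm}\label{least}
There is a constant $m$ with the following property. Suppose $\T$ is a triangulation of $N$ with at most $n$ tetrahedra, and $\bdy F_0$ is transverse to it and meets the triangles of $\bdy N$ in at most $n$ arcs and no closed curves. Then $F_0$ is isotopic, rel boundary, to an admissible, $m$--trivial surface of polynomial complexity.
\end{thm}

\begin{proof}
Give the edges of $\T$ positive weights that are linearly independent over $\mathbb Q$. Choose $F$, isotopic to $F_0$ rel boundary, with least weighted intersection with the $1$--skeleton. After the usual normalization, it meets faces in arcs and tetrahedra in disks, and no disk meets an interior edge of its tetrahedron twice. So $F$ is admissible, of polynomial complexity.

Let $Y$ be $N$ split along $F$, so that $\td F\subset\bdy Y$. Let $J\subset Y$ be a regular neighborhood of the product cells of all dimensions. It is an $I$--bundle with horizontal boundary $E_1$, and its frontier consists of annuli missing the $1$--skeleton. Let $A$ be one of them.

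\claim{There is no annulus $R\subset\td F$, with $\bdy R=\bdy A$, such that replacing $R$ by $A$ gives a surface isotopic to $F$ rel boundary.}

By least weight, $R$ would miss the $1$--skeleton. Each component of $E_1$ meets the $1$--skeleton, so both ends of $R$ would lie on the side of $A$ away from $J$. The new surface would then be folded around $J$ along $A$. The annulus $A$ runs alongside some product $1$--cell, and pushing the fold across it would lower the weight.

\claim{If the curves of $\bdy A$ bound disks $D$ and $D'$ in $\td F$, then these disks lie in $E_1$.}

If the disks were nested, the annulus between them would contradict the first Claim, since $N$ is irreducible. So $D\cup A\cup D'$ bounds a ball $B$ in $Y$. Either disk may be pushed across $B$ to a copy of the other. Hence they have equal weight. By our choice of weights, they meet each edge equally often.

Fix a triangle of $\T$ with corners $1,2,3$. Let $x_i$ be the number of normal arcs cutting off corner $i$ whose handles lie in $D$, minus the number for $D'$. On a side of the triangle, the points in $D$ correspond to the arcs in $D$, except where $\bdy D$ passes between a point and its arc. The annulus $A$ matches these exceptions with those for $D'$. Therefore $x_1+x_2=x_2+x_3=x_3+x_1=0$, and all the $x_i$ vanish.

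It follows that $\bdy B$ is crossed an even number of times along any edge. The same holds along a path from a corner of a triangle to its central region. So $B$ contains either none of the vertices and central regions, or all of them. In the second case $N$ is closed and $Y$ is an $I$--bundle, contradicting quasiconvexity. Every non-product cell has a vertex, a central region or a point of $\bdy N$ in its closure. So $B$ contains no non-product cell, which proves the Claim.

\smallskip
It follows that if a simple closed curve $c\subset E_1$ bounds a disk in $\td F$, that disk lies in $E_1$. Its image under $\sigma$ is the disk bounded by $\sigma c$. By induction the same statement holds for $E_k$. It remains to bound $k$ when $E_k$ contains an essential curve $c$.

Consider a component of $J$ over an essential curve. Its fibers cannot be homotoped in $Y$, rel endpoints, into $\td F$. This is clear if it has no frontier. Otherwise it has a frontier annulus $A$, which is incompressible by the second Claim. If a spanning arc of $A$ were homotopic into $\td F$, then $A$ would be parallel into $\td F$ \cite{wal}, contrary to the first Claim.

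Now lift to the universal cover the annulus swept out as $c$ slides $k$ steps. It crosses $k+1$ lifts of components of $F$ in succession. We have just seen that consecutive ones are distinct. Each separates, so all are distinct. All are preserved by the element of $\pi_1(M)$ that $c$ represents.

The corresponding lifts of $F_0$ are preserved by it too. By quasiconvexity, each point of its axis is within a fixed distance of all of them. Local finiteness now bounds $k$ in terms of $F_0$.
\end{proof}

\section{markings of an incompressible surface}\label{sect-mark}

Keep $N\subset M$ as above. Fix a connected, properly embedded, two-sided, incompressible surface $S\subset N$ with quasiconvex fundamental group. Fix triangulations of $\bdy N$ and of $S$ that agree on $\bdy S$, and call the second one $\tau$. For a homeomorphism $\psi$ of $S$ preserving orientation and fixing $\bdy S$, let $|\psi|$ be its word length in the mapping class group of $S$ rel boundary. The purpose of this section is to prove the following.

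\begin{prop}\label{marking}
Suppose $\T$ is a triangulation of $N$, with $n$ tetrahedra, that subdivides the fixed triangulation of $\bdy N$. If each simplex of $\psi(\tau)$ is a subcomplex of $\T$, then $|\psi|$ is polynomial.
\end{prop}

There is nothing to prove if $S$ is a disk. Otherwise give $S$ a hyperbolic metric with geodesic boundary, or a flat one if it is an annulus. Let $X$ be its universal cover. The letter $C$ will denote constants depending only on the fixed data.

\subsection{Twisting.}
Let $a$ be a simple closed geodesic in $S$, possibly in $\bdy S$, and let $\td a$ be a lift to $X$. We consider closed curves, and arcs with ends on the boundary, in a fixed finite cover of $S$. A lift $\lambda$ of such a curve is a {\it crossing} if its ends separate the ends of $\td a$ in the circle $\bdy X\cup\bdy_\infty X$. Project the left and right ends of $\lambda$ to $\td a$. The signed distance between their images, divided by the length of $a$, is the {\it twisting} $\tw(\lambda)$. We use two standard facts.

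\begin{itemize}
\item[(T1)] If crossings $\lambda$ and $\lambda'$ cover curves that meet $i$ times, then $|\tw(\lambda)-\tw(\lambda')|\le C(i+1)$.
\item[(T2)] There is a finite set of closed curves and arcs $\delta$, each an edge path in $\tau$, with the following property. Suppose $L,B\ge2$. If each $\psi(\delta)$ has geodesic length at most $L$, and all its crossings satisfy $|\tw|\le B$ for every $a$, then $|\psi|\le CB\log L$.
\end{itemize}

For (T1), see \cite{min}: all but a bounded amount of twisting takes place in the embedded collar of $a$.

For (T2), suppose first that $S$ is closed. By the distance formula \cite{mm}, word length is comparable to the sum of the large subsurface projections between a marking and its image. By \cite{cr}, the logarithm of their intersection number is comparable to the same sum with each annular term replaced by its logarithm. The annular terms are $O(B)$, and (T2) follows. If $S$ has boundary, attach a one-holed torus to each boundary curve and apply the closed case. The mapping class group of $S$ is undistorted in the larger group, again by the distance formula.

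\subsection{Curves of intersection.}
A graph in a surface {\it fills} if it contains the boundary and each complementary region lies in a disk.

\begin{lem}\label{graphs}
Suppose $F$ is admissible and $m$--trivial, of complexity $n$. Suppose $\Sigma$ is a properly embedded, $\pi_1$--injective surface which is a subcomplex of the triangulation. There is a sequence $\Gamma_0,\dots,\Gamma_l$ of filling graphs in $\Sigma$, with $l$ polynomial, such that
\begin{enumerate}
\item $\Gamma_l$ contains the $1$--skeleton of $\Sigma$;
\item each $\Gamma_j\cup\Gamma_{j+1}$ is a graph with polynomially many edges; and
\item so is the union of $\Gamma_0$ with any component of $F\cap\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $k=2^jm$. Call a point of $F$ on an edge of $\Sigma$ {\it deep} if the two arcs of $F\cap\Sigma$ at that point both slide $k$ steps in both directions. Let $V_j$ consist of $\bdy\Sigma$ and those closed segments, cut from the edges by $F$, that contain a vertex or a point which is not deep. Away from $\bdy\Sigma$, it is a union of polynomially many intervals, each containing $O(k)$ points of $F$.

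From each endpoint of $V_j$, follow $F\cap\Sigma$ in both directions until it returns to $V_j$. Let $\Gamma_j$ consist of $V_j$, these paths, and the boundaries of the non-product $2$--cells of $\Sigma$.

The other complementary regions are rectangles of first return, and annuli swept out by parallel closed curves of $F\cap\Sigma$. Such curves lie in $P_m$, so they are trivial in $F$ and hence in $\Sigma$. Thus $\Gamma_j$ fills.

Each of the chosen paths lies in $P_k$. By Proposition \ref{spiral}, it meets each interval of $V_{j+1}$ in $O(\nu)$ points. This gives (2). The set $V_0$ contains only polynomially many points of $F$, which gives (3). Finally, no point is deep when $k>W$, so (1) follows from Lemma \ref{weight}.
\end{proof}

\subsection{Auxiliary surfaces.}
By the work of Kahn and Markovic \cite{km}, any two disjoint round circles in $\bdy\mathbb H^3$ are separated by the limit circle of a closed quasi-Fuchsian surface subgroup of $\pi_1(M)$; see \cite{bw,cf} for this formulation. The unit tangent bundle of $M$ is compact. So there are finitely many such subgroups whose conjugates have the following property.
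\begin{itemize}
\item[($*$)] For each geodesic line in $\mathbb H^3$ and each point $p$ on it, one of the limit circles separates the ends of the line and projects to within distance $1$ of $p$.
\end{itemize}

These subgroups are separable \cite{agol}. So by \cite{sco} there is a finite regular cover $\widehat M$ containing embedded quasi-Fuchsian surfaces $F_1,\dots,F_s$, whose lifts to $\mathbb H^3$ realize all these limit circles. We call these lifts {\it planes}. Each plane is within distance $C$ of the convex hull of its limit circle.

Let $\widehat N$ be a component of the preimage of $N$, and $\widehat S\subset\widehat N$ a component of the preimage of $S$. Isotope each $F_i$ to meet $\bdy\widehat N$ in as few curves as possible. Then $F_i\cap\widehat N$ is incompressible, with quasiconvex components. All of this is fixed before $\T$ is given.

\begin{proof}[Proof of Proposition \ref{marking}]
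Lift $\T$ to $\widehat N$. By an isotopy preserving the simplices of the fixed boundary triangulation, arrange that $F_i\cap\bdy\widehat N$ meets the lifted triangulation in polynomially many arcs. Let $F_i^*$ be the surface obtained from $F_i\cap\widehat N$ by Theorem \ref{least}.

Each plane $\Pi$ is thereby replaced by a plane $\Pi^*$ with the same limit circle. We have no uniform control over the distance between $\Pi$ and $\Pi^*$. Over $\bdy\widehat N$, however, they are within distance $C$ of one another. We verify the two hypotheses of (T2).

\claim{The logarithm of the geodesic length of $\psi(\delta)$ is polynomial.}

Since $S$ is quasiconvex, it is enough to bound the length $L$ of the corresponding geodesic in $M$. Suppose $\delta$ is an arc, and lift $\psi(\delta)$ to $\mathbb H^3$. Apply ($*$) at points spaced $C$ apart along the geodesic between its ends. These ends lie over $\bdy\widehat N$, so at least $L/C-C$ distinct planes $\Pi^*$ separate them.

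But $\psi(\delta)$ is a path of $O(n)$ edges. By Lemma \ref{weight}, the logarithm of the number of times it crosses the planes is polynomial. If $\delta$ is closed, the same count applies to the planes separating the ends of its axis, modulo translation along the axis.

\claim{For every $a$, each crossing of $\psi(\delta)$ has polynomial twisting.}

The map $X\to\mathbb H^3$ is a quasi-isometric embedding. Apply ($*$) to the geodesic with the same ends as $\td a$, and let $\Pi$ be the resulting plane. Then $\td a$ crosses $\Pi^*$ an odd number of times. So some component $\lambda$ of $\Pi^*\cap X$ is a crossing. It covers a component of $F_i^*\cap\widehat S$, for some $i$.

Each end of $\lambda$ lies either on the limit circle of $\Pi$ or over $\bdy\widehat N$. In either case, by ($*$), it projects to within $C$ of $p$. Nearest point projections in $X$ and in $\mathbb H^3$ agree up to bounded error. Hence $|\tw(\lambda)|\le C$.

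Now apply Lemma \ref{graphs} to $F_i^*$ and $\widehat S$. Since $\Gamma_j$ fills, it carries a closed curve or arc that has a lift $\lambda_j$ crossing $\td a$. This curve can be chosen to run over each edge a bounded number of times. Two such curves in a graph with polynomially many edges have polynomial intersection number. So by (T1), the twisting changes by at most a polynomial at each step from $\lambda$, through $\lambda_0,\dots,\lambda_l$, to the given crossing of $\psi(\delta)$. This proves the Claim.

\smallskip
The Proposition now follows from (T2).
\end{proof}

\section{triangulations of hyperbolic $3$--manifolds}\label{sect-main}

\begin{thm}\label{main}
Suppose $M$ is a closed, orientable, hyperbolic $3$--manifold containing an embedded quasi-Fuchsian surface. There is a polynomial $p_M$ such that any two triangulations of $M$, with $t_1$ and $t_2$ tetrahedra, are related, up to isomorphism, by at most $p_M(t_1)+p_M(t_2)$ Pachner moves. If both are simplicial, then all the intermediate triangulations may be taken to be simplicial.
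\end{thm}

\begin{proof}
Choose a hierarchy $S_1,\dots,S_r$ for $M$, ending in balls \cite{jac}. We take $S_1$ to be the given surface, and each later $S_i$ to be connected, two-sided and incompressible, with nonempty boundary. The pieces at every stage are irreducible and $\pi_1$--injective. When applying Sections \ref{sect-least} and \ref{sect-mark}, we regard a piece as a submanifold of $M$ by removing a collar.

A finitely generated subgroup of $\pi_1(M)$ is quasiconvex unless it is a virtual fiber group; see \cite[Chapter 4]{afw}. For $i>1$ the group $\pi_1(S_i)$ is free. So every $S_i$ is quasiconvex.

Fix a simplicial triangulation $\T_0$ of $M$ in which each $G_i=S_1\cup\dots\cup S_i$ is a full subcomplex, and let $G_0=\emptyset$. Say that a cell-decomposition {\it respects} $G_i$ if, under some identification with $M$, each simplex of $G_i$ is a subcomplex.

\claim{A simplicial triangulation $\T$ respecting $G_{i-1}$ is close to one respecting $G_i$.}

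Let $N$ be the component of $M$ split along $G_{i-1}$ that contains $S=S_i$. Let $\tau$ be the triangulation of $S$ given by $\T_0$.

First we make $S$ a subcomplex. Push $\bdy S$ slightly in $\bdy N$, so that it is transverse to $\T$, and apply Theorems \ref{least} and \ref{insert}. Then restore the boundary by adding thin annuli in $\bdy N$ and pushing them inward. This can be done in a bounded number of barycentric subdivisions. After an isotopy of $N$ fixing $\bdy N$, the surface $S$ is a subcomplex of a close triangulation.

Next, $S$ has a subdivision of polynomial size which also subdivides $\psi(\tau)$, for some homeomorphism $\psi$ preserving orientation and fixing $\bdy S$. To see this, reduce $S$ to a disk by a bounded number of cuts along simple edge paths, and draw a copy of $\tau$ using these cuts. The subdivision extends over $M$ by coning. By Theorem \ref{subdivide}, we may suppose that it is the triangulation $g_0$ induced on $S$. By Proposition \ref{marking}, $|\psi|$ is polynomial.

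For each generator of the mapping class group, fix a common subdivision of $\tau$ and its image. Writing $\psi$ as a word, we obtain triangulations $g_0,g_1,\dots,g_l$ of $S$, with $g_l$ isotopic to $\tau$ rel boundary. Their number and sizes are polynomial, and of any two consecutive ones, one subdivides the other.

Splitting the interior vertices of $g_0$ in turn thickens $S$ to a product $S\times I$, pinched along $\bdy S$. Let $K_j$ be the cell-decomposition of $M$ in which this product is replaced by $2j+1$ layers of prisms, over
\[
g_0,\ g_1,\ \dots,\ g_j,\ \dots,\ g_1,\ g_0.
\]
Each interface carries the finer of the two adjacent triangulations. Our thickened triangulation subdivides $K_0$. Moreover, $K_j$ and $K_{j+1}$ have a common subdivision of polynomial size, obtained by refining the middle layer of $K_j$ and dividing it in three. By Theorem \ref{subdivide}, $\T$ is close to $K_l$. A face of the middle layer of $K_l$ is a copy of $S$ in which the simplices of $g_l$ are subcomplexes. So $K_l''$ respects $G_i$, which proves the Claim.

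\smallskip
Apply the Claim $r$ times. Since $r$ depends only on $M$, the given triangulation is close to a triangulation $\T$ respecting $G_r$. The complement of $G_r$ consists of open balls, so $G_r$ is the $2$--skeleton of a cell-decomposition of $M$. Both $\T$ and $\T_0$ subdivide it. By Theorem \ref{subdivide}, they are close.
\end{proof}

\begin{cor}
The conclusion of Theorem \ref{main} holds for every closed, orientable, hyperbolic $3$--manifold with $b_1\ge2$. Every closed hyperbolic $3$--manifold has a finite cover for which it holds.
\end{cor}

\begin{proof}
If $b_1\ge2$, some nonzero integral class is not fibered \cite{thu}. A norm-minimizing surface for it has a nonseparating component which is not a fiber, and this component is quasi-Fuchsian. The second statement follows from \cite{km,agol,sco}, as in Section \ref{sect-mark}.
\end{proof}

Our argument leaves several cases open. The degree of $p_M$ depends on the hierarchy, so we obtain no bound that is uniform in $M$. We do not treat manifolds whose only incompressible surfaces are fibers or semi-fibers. For these, the ball in the proof of Theorem \ref{least} can contain every non-product cell. Nor do we treat manifolds with cusps or essential tori, where an essential curve may slide arbitrarily far. Sections \ref{sect-product} and \ref{sect-crush} apply without change in all these cases. For a hyperbolic manifold that is not Haken, the Corollary gives a polynomial bound in a finite cover, and we do not know how to make the moves equivariant.

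\end{document}
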